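\documentclass{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}

\def\a{\alpha}
\def\b{\beta}
\def\e{\varepsilon}
\def\k{\kappa}
\def\la{\lambda}
\def\La{\Lambda}
\def\s{\sigma}
\def\E{\mathbb{E}}
\def\PP{\mathbb{P}}
\DeclareMathOperator{\artanh}{artanh}

\begin{document}

\title[Random Schur flows]{Random Schur flows and white noise for the modified KdV equation on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Schur flow is an integrable discretization of the modified Korteweg--de Vries equation. We start the doubly infinite flow from independent Verblunsky coefficients in equilibrium and prove that it has a continuum limit. The limit is a deterministic, measure preserving flow on white noise on the whole line, and it solves the renormalized defocusing mKdV equation in a Lagrangian form. The proof rests on Darboux transformations built from Schur's algorithm and on a multiscale estimate for the level lines of the Weyl solutions. The long time velocities of these lines are found in terms of modified Bessel functions.
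\end{abstract}

\maketitle

\section{Introduction}

In 1975--76 M. Ablowitz and J. Ladik \cite{AL} found integrable lattice versions of several dispersive equations. Among them is the {\it Schur flow}
\begin{equation}\label{schur}
\a_n'=(1-\a_n^2)(\a_{n+1}-\a_{n-1}),\qquad -1<\a_n<1,
\end{equation}
which discretizes the defocusing modified Korteweg--de Vries (mKdV) equation
\begin{equation}\label{mkdv}
v_t=v_{xxx}-6v^2v_x .
\end{equation}
For smooth $v$ one passes from \eqref{schur} to \eqref{mkdv} by putting $\a_n(3t/\e^3)=\e v(\e n+6t/\e^2,t)$ and letting $\e\to0$. Thirty years later L. Golinskii \cite{Go} solved the semi-infinite Schur flow by means of orthogonal polynomials on the unit circle. There the $\a_n$ are the Verblunsky coefficients of a measure, and the flow multiplies this measure by $e^{t(\zeta+\zeta^{-1})}$ and normalizes it. He also gave the Lax form of the doubly infinite system. B. Simon \cite{S2} went on to describe the long time behavior on the half-line.

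On the whole lattice \eqref{schur} has a family of equilibrium states, in which the $\a_n$ are independent with density proportional to $(1-\a^2)^{\b-1}$ (see, e.g., \cite{Sp}). As $\b\to\infty$ these states turn into white noise. One would like to know whether the dynamics has a limit too, for this would be a flow of \eqref{mkdv} on white noise on the line. Such data are out of reach of the deterministic theory, which holds in $H^s(\mathbb R)$ exactly for $s>-1/2$ \cite{HKV}. White noise does not decay, it fails to be locally in the critical space $H^{-1/2}$, and its square and cube are not distributions even after Wick ordering. Our goal is to prove that the limit exists and is a function of the initial noise.

Let us fix the notation. We describe a field $v$ by its primitive $H$. Primitives which differ by a constant are identified, and we normalize them by $H(0)=0$. Translations act by $T_xH=H(\cdot+x)-H(x)$, and convergence refers to the metric
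$$ \varrho(H,H^*)=\sum_{j\ge1}2^{-j}\min\Big(1,\sup_{|x|\le j}|H-H^*|\Big). $$
Thus $v$ is white noise when $H$ is a standard two-sided Brownian motion.

In the variables $u_n=\artanh\a_n$ the system \eqref{schur} reads $u_n'=\tanh u_{n+1}-\tanh u_{n-1}$, $n\in\mathbb Z$. The right-hand side is bounded and Lipschitz in the supremum norm, so there is a unique global solution for all initial data. Take the equilibrium data with $\b=1/(2\e)$ and put
\begin{equation}\label{scale}
H^\e(x,t)=\sum_{-c_\e t<\e n\le x-c_\e t}u_n(3t/\e^3),\qquad c_\e=\frac6{\e^2}-\frac6\e+2,
\end{equation}
with the usual change of sign for $x<0$. By Donsker's theorem $H^\e(\cdot,0)$ converges in law to Brownian motion.

For $\la>0$ let $p=p^\la$ and $q=q^\la$ be the solutions on the whole line of the Riccati equations
\begin{equation}\label{ric}
(p+2H)'=-2\la\sinh p,\qquad (q+2H)'=2\la\sinh q .
\end{equation}
They exist and are unique for every locally bounded measurable $H$ (Lemma 2). Put
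$$ w^\la(x;H)=\la\big(e^{p(x)}+e^{q(x)}\big). $$
On continuous functions define the {\it Darboux transformation} and its inverse by
\begin{equation}\label{darb}
B_\k H=H+q^\k,\qquad B_\k^{-1}H=H+p^\k .
\end{equation}

Here is the main result.

\smallskip\noindent
{\bf Theorem 1}. {\it There are measurable maps $\Phi_t$, $t\in\mathbb R$, of the Wiener space into itself with the following properties.
\begin{enumerate}
\item They preserve the Wiener measure and commute with translations. Almost surely $\Phi_0H=H$ and $\Phi_{t+s}H=\Phi_t\Phi_sH$, and $\Phi_tH$ is continuous in $t$ in probability.
\item Let the random Schur flows be realized on one probability space in such a way that $H^\e(\cdot,0)\to H$ in probability as $\e\to0$. Then
$$ H^\e(\cdot,t)\to\Phi_tH\quad\text{in probability for every } t\in\mathbb R. $$
\item For $t\ge0$ there are nonrandom numbers $A(\La,t)$ such that, in probability,
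$$ \Phi_tH=\lim_{\La\to\infty}T_{A(\La,t)}\big(B_\La B_{2\La}^{-1}\big)^{\lfloor96\La^3t/7\rfloor}H . $$
\item For each $\la\ge1$ there is a function $y^\la(x,t)$, $t\ge0$, depending measurably on $H$, with $y^\la(0,0)=0$ and $\partial_xy^\la(x,t)=w^\la(x;\Phi_tH)$, such that the level lines defined by $y^\la(X^\la(t),t)=0$ satisfy
\begin{equation}\label{lagr}
y^b(X^a(t),t)=4(b^2-a^2)\int_0^tw^b(X^a(\tau);\Phi_\tau H)\,d\tau
\end{equation}
almost surely, for all $a,b\ge1$ and $t\ge0$.
\end{enumerate}}

\smallskip\noindent
{\sl Remarks}. 1. Relation \eqref{lagr} is the form in which we make sense of \eqref{mkdv}. For smooth bounded $v$ the function $1/w^\la$ is the diagonal Green's function of $-\partial^2+Q+\la^2$, where $Q=v_x+v^2$, and \eqref{mkdv} gives
$$ \partial_ty^\la=(4\la^2-2Q)\,\partial_xy^\la . $$
The term $Q$, which is meaningless for white noise, is the same for all $\la$. So it drops out of the relative motion of two level lines, and \eqref{lagr} is what remains. Conversely, in the smooth case the expansion of this relation in powers of $1/\la$ returns the KdV equation for the Miura image $Q$, up to a time dependent translation. For our flow that translation is fixed by Theorem 10.

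2. The term $-6/\e$ in $c_\e$ is the Wick counterterm, so formally the limit equation is $v_t=v_{xxx}-6(v^2-\infty)v_x$. A nonrandom counterterm removes only the mean of the transport by $v^2$. The main difficulty is to show that the displacement produced by its fluctuations, on all scales together, stays finite.

3. The flow is singled out by statements (2) and (3). We do not claim uniqueness among all processes satisfying \eqref{lagr}, nor convergence of smooth solutions with mollified data.

\smallskip
For the KdV equation, invariance of white noise was proved on the circle in \cite{QV,Oh} and on the line by Killip, Murphy and Vi\c san \cite{KMV}. In that case the noise lies half a derivative above the threshold of well-posedness. For mKdV on the line, the closest result known to us is the invariance of the Gibbs measure \cite{FKV}, whose samples are a full derivative smoother than white noise. On the circle, white noise is a weak limit of invariant measures for mKdV \cite{OQV}, and the cubic Schr\"odinger equation with white noise data is treated in the recent preprint \cite{NLS}. Angelopoulos, Killip and Vi\c san \cite{AKV} constructed the dynamics of a discrete white noise for the focusing Ablowitz--Ladik system and left its continuum limit open. Continuum limits for deterministic decaying data are obtained in \cite{KO1,KO2}.

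We borrow several ideas. Approximation by commuting flows, and the use of the reciprocal Green's function as a conserved density, come from Killip and Vi\c san \cite{KV}. The lattice Darboux transformation is a form of the known fully discrete mKdV equation. Its measure preserving property is a theorem of Burke type, as in \cite{OY,CS}. The computation of the mean in Lemma 6 follows an argument of Zamolodchikov \cite{Za}.

The paper is arranged as follows. Section 2 contains the algebraic part of the proof and Section 3 the multiscale estimate. Statements (1)--(3) are obtained in Section 4. In Section 5 we prove statement (4) and find the long time behavior of the level lines.

\section{Proof of Theorem 1: Darboux transformations}

\noindent
{\bf Lemma 2}. {\it For locally bounded measurable $H$, each equation in \eqref{ric} has a unique solution on $\mathbb R$. It depends continuously on $(H,\la)$ in the sense of locally uniform convergence. If a jump of size $u$ is added to $H$ at $x_0$, then $p(x)$ and $q(x)$ change by at most $2|u|e^{-2\la|x-x_0|}$.}

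\smallskip\noindent
{\it Proof}. Solutions of the first equation extend indefinitely to the right. The difference $\Delta$ of two of them obeys $|\Delta|'\le-4\la\sinh(|\Delta|/2)$, so both $|\Delta|$ and $\tanh(|\Delta|/4)$ decay at least like $e^{-2\la x}$. Hence two solutions started at $-R$ differ at $x$ by at most $4\artanh e^{-2\la(x+R)}$, whatever their initial values. This gives existence, uniqueness and the last assertion, and it reduces continuity to the same question on a finite interval. For $q$ reverse the direction of $x$. \hfill$\square$

\smallskip
Equations \eqref{ric} come from the Dirac system
\begin{equation}\label{dirac}
\psi'=(H'\s_3+\la\s_1)\psi,\qquad
\s_1=\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad
\s_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix},
\end{equation}
where a jump $u$ of $H$ multiplies $\psi=(\psi^1,\psi^2)$ by $e^{u\s_3}$. The Weyl solutions $\psi_-$ and $\psi_+$ are those with $\psi^2/\psi^1=e^p$ and $\psi^2/\psi^1=-e^q$, respectively. We have $(\psi^1\psi^2)'=\la|\psi|^2$. So, up to a factor, $\psi_\pm$ is characterized by the inequality $\mp\psi^1\psi^2>0$ on $\mathbb R$, and also by square integrability at $\pm\infty$.

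Note that $w^\la=\partial_x\log|\psi_-^1/\psi_+^1|$. If $H$ depends on a parameter $\tau$ and $\partial_\tau\psi_\pm=M\psi_\pm$, then $\partial_\tau\log|\psi_-^1/\psi_+^1|=M_{12}w^\la/\la$. Therefore
\begin{equation}\label{cons}
\partial_\tau\int_x^{x'}w^\la=V^\la w^\la\Big|_x^{x'},\qquad V^\la=M_{12}/\la .
\end{equation}

Let $\Omega_\e$ be the space of step functions $H$ with jumps $u_n$ at the points of a lattice $x_n=x_0+\e n$. Under the measure $\PP=\PP_\e$ the point $x_0$ is uniform modulo $\e$, and the $u_n$ are independent with density proportional to $(\cosh u)^{-2\b}$. Translations preserve $\PP$ and act ergodically. Let $S_t$ denote the Schur flow for the time $3t/\e^3$, the lattice being kept fixed. The random shift of the lattice moves the functions \eqref{scale} by at most $\e$, so it is enough to prove Theorem 1 for
$$ \Phi_t^\e=T_{-c_\e t}S_t . $$

Given $\k>0$, put $z=e^{-2\k\e}$, $2U_n=q^\k(x_n-0)$ and $2Y_n=q^\k(x_{n-1}+0)$. Then \eqref{ric} becomes
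\begin{equation}\label{alg}
\tanh Y_n=z\tanh U_n,\qquad u_n=U_n-Y_{n+1}.
\end{equation}
This is Schur's algorithm: $\tanh U_n=f_n(z)$, where $f_n$ is the Schur function with parameters $\a_n,\a_{n+1},\dots$ \cite[Section 1.3]{S1}. Define $B_\k$ on $\Omega_\e$ as the map which replaces $u_n$ by
\begin{equation}\label{B}
\tilde u_n=U_{n+1}-Y_n .
\end{equation}
A tilde will mark quantities attached to $\tilde H=B_\k H$. By \eqref{alg}, \eqref{B} and uniqueness in Lemma 2,
\begin{equation}\label{ptilde}
\tilde p^\k(x_n-0)=-2Y_n,\qquad\tilde p^\k(x_n+0)=-2U_{n+1}.
\end{equation}
These relations recover $U_n$, and then $u_n$, from an arbitrary sequence $\tilde u$. So $B_\k$ is a homeomorphism of the sequence space with the product topology. Moreover $\tilde H=H+U_n+Y_n$ on $(x_{n-1},x_n)$, up to a constant. Lemma 2 now shows that
\begin{equation}\label{conv}
H^\e\in\Omega_\e,\quad H^\e\to H,\quad H\text{ continuous}\quad\Longrightarrow\quad B_\k^{\pm1}H^\e\to B_\k^{\pm1}H,
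\end{equation}
with the limits given by \eqref{darb}.

From now on a bound in $L^r(\PP)$ is asserted for each fixed $r<\infty$ and all $\e$ small enough in terms of $r$, with a constant which may depend on $r$. Only finitely many values of $r$ are used.

\smallskip\noindent
{\bf Lemma 3}. {\it The maps $B_\k$, $S_t$, $T_x$ commute with one another and preserve $\PP$. For $1\le\la\le1/\e$ and every position of the lattice,
\begin{equation}\label{mom}
\|e^{|p^\la(x)|}-1\|_r+\|e^{|q^\la(x)|}-1\|_r\le C\la^{-1/2},\qquad\|u_n\|_r\le C\e^{1/2}.
\end{equation}
As $\e\to0$ the laws of $p^\la(x)$ and $q^\la(x)$ tend to the law with density proportional to $e^{-\la\cosh p}$.}

\smallskip\noindent
{\it Proof}. 1. The sequence $U_n$, read from right to left, is a stationary Markov chain. Give $U_{n+1}$ the density
$$ \pi(U)=\mathrm{const}\cdot\big(1+(1-z^2)\sinh^2U\big)^{-\b}. $$
Then, by \eqref{alg}, the pair $(U_n,U_{n+1})$ has a density proportional to
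$$ \big[\cosh U_n\cosh U_{n+1}\,(1-z\tanh U_n\tanh U_{n+1})\big]^{-2\b}, $$
which is symmetric. So $\pi$ is a reversible law. It is the law of $U_n$, because the chain forgets its starting point. Reversal exchanges the formulas for $u_n$ and $\tilde u_n$, and hence $B_\k$ preserves $\PP$.

The density of $Z=(1-z^2)^{1/2}\sinh U$ is $(1+Z^2)^{-\b}$ times a decreasing function of $|Z|$. Therefore $\|Z\|_r\le C\b^{-1/2}$. Since $\b(1-z^2)\ge c\k$ for $\k\e\le1$, and $|q^\k|\le2|U_n|$ on $(x_{n-1},x_n)$, we get \eqref{mom} for $q$. The case of $p$ follows by reflection, and that of $u_n$ by taking $z=0$. The limit law is read off from $\pi$.

2. Let $\la\ne\k$, $k=\tanh\k\e$, $l=\tanh\la\e$, and
$$ G_n=e^{Y_n\s_3}(k+l\s_1)e^{U_n\s_3}. $$
We claim that
\begin{equation}\label{inter}
G_{n+1}e^{\la\e\s_1}e^{u_n\s_3}=e^{\la\e\s_1}e^{\tilde u_n\s_3}G_n .
\end{equation}
By \eqref{alg} and \eqref{B}, with $U=U_{n+1}$ and $Y=Y_{n+1}$, this says that conjugation by $e^{Y\s_3}$ takes the matrix $(k+l\s_1)e^{U\s_3}(1+l\s_1)$ to its transpose. Its off-diagonal entries are $l(ke^U+e^{-U})$ and $l(e^U+ke^{-U})$. So we need $e^{2Y}=(e^{2U}+k)/(ke^{2U}+1)$, which is the first relation in \eqref{alg}.

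Thus $G_n$ maps the values at $x_n-0$ of solutions of \eqref{dirac} for $H$ to those of solutions for $\tilde H$. It has positive entries, so it maps $\psi_-$ to $\tilde\psi_-$. Let $U_n^\la$, $Y_n^\la$ be defined with $\la$ in place of $\k$, and put $\Delta_n=U_n^\la-U_n$. The Schwarz--Pick lemma for $f_n$ gives $2|\Delta_n|<|\log(k/l)|$. The image of $\psi_+$ is proportional to
$$ e^{Y_n\s_3}\big(k-le^{2\Delta_n},\ l-ke^{2\Delta_n}\big), $$
whose components have opposite signs. Hence it is $\tilde\psi_+$, and
\begin{equation}\label{Z}
\tilde U_n^\la=Z_n-Y_n,\qquad e^{2Z_n}=\frac{ke^{2\Delta_n}-l}{k-le^{2\Delta_n}} .
\end{equation}
It follows that $\tilde Y_n^\la=\tilde U_{n-1}^\la-\tilde u_{n-1}=Z_{n-1}-U_n$. So the jumps of $B_\la B_\k H$ are $u_n+Z_{n+1}-Z_{n-1}$. As $Z_n$ is symmetric in $\k$ and $\la$, the maps $B_\k$ and $B_\la$ commute.

3. As $z\to0$, \eqref{alg} and \eqref{B} give $\tilde u_{n-1}=u_n+z(\a_{n+1}-\a_{n-1})+O(z^2)$, uniformly in $n$ and in the sequence. Thus $T_{-\e}B_\k$ is a consistent one-step scheme for the Schur flow with step $z$. Its powers converge to the flow in the supremum norm. So $S_t$ preserves $\PP$ and commutes with every $B_\k$. \hfill$\square$

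\smallskip
We shall compare $S_t$ with the following family. Fix $\La\ge4$. Let $\k(\tau)$ solve $\k'=4\k^4$, $\k(0)=\La$. It reaches $2\La$ at the time $\tau_\La=7/(96\La^3)$. Put
$$ h_{j\tau_\La+\tau}=B_{\k(\tau)}B_\La^{-1}\big(B_{2\La}B_\La^{-1}\big)^j,\qquad 0\le\tau\le\tau_\La,\quad j=0,1,\dots $$

\noindent
{\bf Lemma 4}. {\it Along $S_t$ the law \eqref{cons} holds with
\begin{equation}\label{VS}
V^\la(x)=\frac3{\la\e^3}\big[\sinh2\la\e+\a_{n-1}\sinh2\la(x_n-x)-\a_n\sinh2\la(x-x_{n-1})\big]
\end{equation}
for $x_{n-1}<x<x_n$. Along $h_t$ it holds for $1\le\la\le\La/2$ with
\begin{equation}\label{Vh}
V^\la(x)=-\frac{4\k^4}{\k^2-\la^2}\cdot\frac{2\k}{w^\k(x)}+O(\e),
\end{equation}
where $\k$ is the current value of $\k(\tau)$, and the error is bounded in $L^r$ by $C(\La)\e$. Along $S_th_t$ it holds with the sum of \eqref{VS} and \eqref{Vh}. In each case $V^\la$ is evaluated at the current configuration.}

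\smallskip\noindent
{\it Proof}. For \eqref{schur} put, on $(x_{n-1},x_n)$,
$$ M=\s_1\sinh2\la\e+\a_{n-1}\s_3e^{2\la(x_n-x)\s_1}+\a_n\s_3e^{-2\la(x-x_{n-1})\s_1}. $$
Then $\partial_xM=\la[\s_1,M]$. Since $e^{2u_n\s_3}(1-\a_n\s_3)=1+\a_n\s_3$, we also have
$$ M(x_n+0)-e^{u_n\s_3}M(x_n-0)e^{-u_n\s_3}=(\a_{n+1}-\a_{n-1})\s_3=u_n'\s_3 . $$
This is the zero curvature form of the Schur flow. So the equation $\partial_\tau\psi=M\psi$ carries solutions of \eqref{dirac} to solutions. As $M$ is bounded, it preserves square integrability at $\pm\infty$. Now \eqref{cons} gives \eqref{VS} after the change of time.

Next let a dot denote $\partial_\k$. The Weyl solutions $G_n\psi_\pm(x_n-0)$ for $B_\k H$ evolve by the matrix
$$ M_n=\dot G_nG_n^{-1}=\dot Y_n\s_3+e^{Y_n\s_3}\big(\dot k+\dot U_n(k+l\s_1)\s_3\big)(k+l\s_1)^{-1}e^{-Y_n\s_3}. $$
The Schwarz--Pick lemma for $f_n$ and $zf_n$ gives $|\dot U_n|,|\dot Y_n|<\dot k/(2k)$. Hence $\|M_n\|\le C(\La)e^{2|Y_n|}$. Let $\la\to\k$ in \eqref{Z} and use \eqref{ptilde}. At the point $x_n-0$ we find
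$$ \frac{\tilde w^\k}\k=e^{-2Y_n}\Big(1+\frac{\dot k-2k\dot U_n}{\dot k+2k\dot U_n}\Big)=\frac{2\dot k\,e^{-2Y_n}}{\dot k+2k\dot U_n}, $$
and so
$$ (M_n)_{12}=-\frac{l\,e^{2Y_n}(\dot k+2k\dot U_n)}{k^2-l^2}=-\frac{\dot k\,l}{k^2-l^2}\cdot\frac{2\k}{\tilde w^\k}. $$
Here $\dot k\,l/(k^2-l^2)=\la/(\k^2-\la^2)+O(\e^2)$. On $(x_{n-1},x_n)$ the matrix $M$ is $M_n$ conjugated by $e^{-\la(x_n-x)\s_1}=1+O(\e)$, and $\tilde w^\k$ varies by $O(\e)$ in $L^r$. Multiplying by $\k'=4\k^4$ we obtain \eqref{Vh}.

Finally, $S_th_{t'}=h_{t'}S_t$. So the two partial derivatives of $\int w^\la$ in $t$ and $t'$ are given by \eqref{cons} at the same configuration. They are jointly continuous as long as $j$ is fixed, and the chain rule gives the last assertion. \hfill$\square$

\section{Proof of Theorem 1: level lines}

For a function $F$ on $\Omega_\e$ we write $F(x)=F(T_xH)$. Put
$$ D^\la=w^\la/\E w^\la,\qquad d\PP^\la=D^\la\,d\PP, $$
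and let $\E^\la$ be the expectation under $\PP^\la$. By \eqref{mom}, for $1\le\la\le1/\e$,
\begin{equation}\label{D}
\|D^\la-1\|_r\le C\la^{-1/2},\qquad\|1/D^\la\|_r\le C .
\end{equation}
In this section the constants $C$ do not depend on $\e$, $N$, $\La$ or $t$.

Let $1\le N\le1/\e$, and let $F^{(n)}$ denote $F$ with $u_n$ replaced by an independent copy. We call $F$ {\it regular at scale} $N$ if there is a number $F_0$, $|F_0|\le C$, such that for every position of the lattice
$$ \|F-F_0\|_r\le CN^{-1/2},\qquad\|F-F^{(n)}\|_r\le C\e^{1/2}e^{-N|x_n|}. $$
Sums and products of regular functions are regular. By Lemmas 2 and 3, $D^\la$ and $\la/w^\la$ are regular for $N\le\la\le1/\e$, and so are $N^{1/2}(\cosh p^\la-1)$ and $N^{1/2}(\cosh q^\la-1)$. The same is true of the two coefficients $\a_n$ next to the origin, even if they are multiplied by bounded functions of the position of the lattice.

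For $L>0$ put
$$ \langle F\rangle_L=\sup_{x\in\mathbb R}\,(1+|x|/L)^{-3/4}\Big|\int_0^xF\Big| . $$

\noindent
{\bf Lemma 5}. {\it Let $L\ge N^2$, let $F$ be regular at scale $N$, and let $N\le\la\le1/\e$. Then}
$$ \|\langle F-\E F\rangle_L\|_8\le CN^{-1}L^{1/2},\qquad\|\langle D^\la-1\rangle_L\|_8\le CN^{-3/2}L^{1/2}. $$

\noindent
{\it Proof}. Fix the lattice and let $\Sigma=\int_0^xF$, $x>0$. Reveal the $u_n$ one at a time. Burkholder's inequality \cite{Bu} and Minkowski's inequality give
$$ \|\Sigma-\E\Sigma\|_8^2\le C\sum_n\|\Sigma-\Sigma^{(n)}\|_8^2\le C\e\sum_n\Big(\int_0^xe^{-N|x'-x_n|}dx'\Big)^2\le CN^{-2}x . $$
The conditional mean of $F(x')-\E F$ given the lattice is $\e$-periodic, has mean zero, and is $O(N^{-1/2})$. Its integral is at most $CN^{-1/2}\min(\e,x)\le CN^{-1}x^{1/2}$. Thus
\begin{equation}\label{crude}
\Big\|\int_0^x(F-\E F)\Big\|_8\le CN^{-1}x^{1/2}.
\end{equation}
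By \eqref{ric}, $w^\la=\la(\cosh p+\cosh q)+(q-p)'/2$. Apply \eqref{crude} to $N^{1/2}(\cosh p+\cosh q-2)$ and \eqref{mom} to the boundary terms. Since $\E w^\la\ge2\la$, we get
\begin{equation}\label{fine}
\Big\|\int_0^x(D^\la-1)\Big\|_8\le CN^{-3/2}(1+x^{1/2}).
\end{equation}
For any $F$, dyadic subdivision and stationarity give
$$ \Big\|\sup_{|x|\le R}\Big|\int_0^xF\Big|\Big\|_8\le C\sum_{j\ge0}2^{j/8}\Big\|\int_0^{R2^{-j}}F\Big\|_8 . $$
For $F-\E F$ the sum is at most $CN^{-1}R^{1/2}$. For $D^\la-1$ use \eqref{fine} when $R2^{-j}\ge1$ and \eqref{crude} otherwise. The result is $C(N^{-3/2}R^{1/2}+N^{-1}R^{1/8})$, which is at most $CN^{-3/2}R^{1/2}$ for $R\ge N^2$. It remains to sum over $R=2^iL$ with the weights $2^{-3i/4}$. \hfill$\square$

\smallskip
We shall integrate up to random points. Suppose that $\int_0^xD^\la=\eta$. Then $|x|\le|\eta|+\langle D^\la-1\rangle_L(1+|x|/L)^{3/4}$, and Young's inequality yields
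$$ 1+|x|/L\le C\big(1+|\eta|/L+\langle D^\la-1\rangle_L^4/L^4\big). $$
Let $L\ge N^2$ and $N\le a,\la\le1/\e$, and let the configuration have the law $\PP^a$. If $\eta$ is any random variable with $\E^a|\eta|\le CL$, then H\"older's inequality, \eqref{D} and Lemma 5 give
\begin{equation}\label{window}
\E^a\Big|\int_0^xF\Big|\le C\|\langle F\rangle_L\|_8 .
\end{equation}

Let $g$ be an invertible map of $\Omega_\e$ which preserves $\PP$ and commutes with translations. An integrable function $J$ is a {\it flux} of $g$ at the level $\la$ if
\begin{equation}\label{flux}
J(T_xH)-J(H)=\int_0^x\big[D^\la(x';gH)-D^\la(x';H)\big]dx' .
\end{equation}
By ergodicity a flux is determined by $g$ and by its mean $m=\E J$. Define $s$, $\xi$ and $\hat g$ by
$$ \int_0^sD^\la(x;gH)\,dx=-J(H),\qquad\xi=s+m,\qquad\hat gH=T_sgH . $$
If $J'$ is a flux of $g'$, then $J+J'\circ g$ is a flux of $g'g$, and
\begin{equation}\label{cocycle}
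\xi(g'g)=\xi(g)+\xi(g')\circ\hat g .
\end{equation}
The translation $T_c$ has the flux $\int_0^cD^\la$, with $m=c$, $s=-c$ and $\xi=0$. For $g=\mathrm{id}$ and $J=-\eta$ we denote $\hat g$ by $\Theta_\eta$. This is the shift by $\eta$ in the coordinate $\int_0^xD^\la$, and it commutes with every $\hat g$.

Each family $g_\tau$ of Lemma 4 comes with the fluxes
$$ J_t^\la(H)=\int_0^t(V_\tau^\la D^\la)(g_\tau H)\,d\tau . $$
The function $y^\la(x,\tau)=J^\la_\tau+\int_0^xD^\la(x';g_\tau H)\,dx'$ satisfies $\partial_xy^\la=D^\la$ and $\partial_\tau y^\la=V^\la D^\la$. So $s^\la$ is the position at time $t$ of the level line $y^\la=0$, and $\xi^\la$ measures its fluctuation. For $S_th_t$ this flux coincides with the one obtained by composition, since the means agree. It is convenient to add the level $\la=\infty$, with $y^\infty=x$, $D^\infty=1$ and $V^\infty=s^\infty=m^\infty=0$.

\smallskip\noindent
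{\bf Lemma 6}. {\it The map $\hat g$ preserves $\PP^\la$. For a family $g_\tau$ of Lemma 4 and two levels $a,b$ put
$$ W_\tau=(V_\tau^b-V_\tau^a)D^b,\qquad I(H)=\int_0^tW_\tau(\hat g_\tau H)\,d\tau, $$
where the hats refer to the level $a$. Then almost surely
\begin{equation}\label{I}
y^b(s^a,t)=I,\qquad\int_0^{s^b-s^a}D^b(x;\hat g_tH)\,dx=-I,
\end{equation}
and $\E^aI=m^b-m^a$.}

\smallskip\noindent
{\it Proof}. Put $X(x)=x+s(T_xH)$. By \eqref{flux}, the map $X$ takes the measure $D^\la(x;H)dx$ to $D^\la(x;gH)dx$. In particular $X(x)/x\to1$ as $x\to\infty$. For bounded $F$,
$$ \int_0^xF(\hat gT_{x'}H)D^\la(x';H)\,dx'=\int_{X(0)}^{X(x)}(FD^\la)(T_{x'}gH)\,dx' . $$
Dividing by $x$ and applying the ergodic theorem, we get $\E^\la(F\circ\hat g)=\E^\la F$.

The change of variables $(x,\tau)\mapsto(y^a,\tau)$ is locally bi-Lipschitz. In the new variables $\partial_\tau y^b=W_\tau$ almost everywhere. Integration gives the first identity in \eqref{I} for almost every level line. It then holds almost surely for the line through the origin, because $\Theta_\eta$ preserves $\PP^a$. The second identity follows from $y^b(s^b,t)=0$.

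To find the mean, put $j_\tau^\la=V_\tau^\la D^\la$ and
$$ \Gamma(x)=\int_0^t\E\big[j_\tau^b(x)D^a(0)-D^b(x)j_\tau^a(0)\big]d\tau . $$
This function is continuous, and $\Gamma(0)=\E^aI$. For test functions $\varphi,\chi$ the expectation of $(\int\varphi D^a)(\int\chi D^b)$ at $g_\tau H$ does not depend on $\tau$. Differentiating by \eqref{cons} and integrating in $\tau$, we get $\iint\varphi(x)\chi'(x')\Gamma(x'-x)\,dx\,dx'=0$. So $\Gamma$ is constant. By the mean ergodic theorem its average over a long interval tends to $m^b-m^a$. \hfill$\square$

\smallskip
The next lemma is the central estimate.

\smallskip\noindent
{\bf Lemma 7}. {\it Let $t\ge0$. Suppose that either $g_t=S_t$ and $1\le N\le1/\e$, or $g_t=h_t$, $1\le N\le\La/2$, and $\e$ is small in terms of $\La$ and of an upper bound for $t$. Then}
$$ \E|\xi^N(g_t)|^{1/2}\le C(1+t)^{1/4}N^{-1/8}. $$

\noindent
{\it Proof}. Put $a=N$. Let $b=2N$ if $2N$ is still in the allowed range, and let $b=\infty$ otherwise. In the latter case $N$ is comparable with $1/\e$ or with $\La$, respectively. In all cases \eqref{VS} and \eqref{Vh} show that
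\begin{equation}\label{split}
V_\tau^b-V_\tau^a=N^2F_\tau+R_\tau,\qquad\|R_\tau\|_4\le N^{-1}(1+t)^{-1/2},
\end{equation}
with $F_\tau$ regular at scale $N$. For $S_t$ we have $R_\tau=0$; here one uses that
$$ 0\le\frac{\sinh4Nx}{2N}-\frac{\sinh2Nx}N\le CN^2\e^3,\qquad0\le x\le\e . $$
Put
$$ L=(1+t)N^{5/2},\qquad\delta=(1+t)^{1/2}N^{-1/4}=N^{-3/2}L^{1/2}. $$
We are going to prove that
\begin{equation}\label{step}
\E^a|\xi^b-\xi^a|\le C\delta .
\end{equation}

1. Define $x(\eta)$ by $\int_0^{x(\eta)}D^a=\eta$, and put $\gamma_\eta=\int_0^{x(\eta)}(D^b-D^a)$. By \eqref{I}, $I(\Theta_\eta H)$ is the increment of $y^b$ along the line $y^a=\eta$. Comparing this line with the line $y^a=0$, we get
$$ I(\Theta_\eta H)-I(H)=\gamma_\eta(\hat g_tH)-\gamma_\eta(H). $$
By \eqref{window} and Lemmas 5 and 6, the right-hand side has norm at most $C\delta$ in $L^1(\PP^a)$ for $0\le\eta\le L$.

2. Since $\hat g_\tau$ commutes with $\Theta_\eta$ and preserves $\PP^a$,
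$$ \E^a\Big|\frac1L\int_0^LI\circ\Theta_\eta\,d\eta-\E^aI\Big|\le\int_0^t\E^a\Big|\frac1L\int_0^L(W_\tau-\E^aW_\tau)\circ\Theta_\eta\,d\eta\Big|\,d\tau . $$
The term $R_\tau$ in \eqref{split} contributes at most $Ct\sup_\tau\|R_\tau\|_4\le C\delta$. For the main term the inner integral equals
$$ N^2\int_0^{x(L)}\big(F_\tau D^b-\E^a(F_\tau D^b)\big)D^a\,dx . $$
The integrand is regular at scale $N$ and has mean zero under $\PP$. By \eqref{window} and Lemma 5 this term contributes at most $CtNL^{-1/2}\le C\delta$. Together with step 1 and Lemma 6, this gives
$$ \E^a|I-(m^b-m^a)|\le C\delta . $$

3. By \eqref{I},
$$ s^b-s^a+I=-\int_0^{s^b-s^a}\big(D^b(x;\hat g_tH)-1\big)dx . $$
The configuration $\hat g_tH$ has the law $\PP^a$, and $\E^a|I|\le CtN^2\le CL$. So \eqref{window} with $\eta=-I$ and Lemma 5 give $\E^a|s^b-s^a+I|\le C\delta$. Adding the bound of step 2, we arrive at \eqref{step}.

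By \eqref{D} and the Schwarz inequality, \eqref{step} implies $\E|\xi^b-\xi^a|^{1/2}\le C\delta^{1/2}$. Apply this to $N,2N,4N,\dots$ until the level $\infty$ is reached, and add the results, using $\xi^\infty=0$. \hfill$\square$

\section{Proof of Theorem 1: passage to the limit}

We first compute the mean flux of the Schur flow. Let $K_\nu$ be the modified Bessel functions of the second kind, and put
\begin{equation}\label{mu}
\mu(\la)=4\la^2+4\la\,\frac{K_0(\la)}{K_1(\la)} .
\end{equation}

\noindent
{\bf Lemma 8}. {\it For fixed $\la\ge1$ we have $m^\la(S_t)/t-c_\e\to\mu(\la)$ as $\e\to0$. The left-hand side does not depend on $t$.}

\smallskip\noindent
{\it Proof}. We have $m^\la(S_t)/t=\E(V^\la w^\la)/\E w^\la$. Fix the lattice and put $F(x)=\E\cosh p(x_{n-1}+x)$ for $0<x<\e$. Let $\bar F$ be the average of $F$. The laws of $p$ and $q$ are even and are exchanged by reflection, so the denominator equals $2\la\bar F$.

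By \eqref{cons} and the invariance of $\PP$, the mean of $(V^\la w^\la)(x)$ does not depend on $x$. We evaluate it at $x_n-0$, where $V^\la=3\la^{-1}\e^{-3}(1-\a_n)\sinh2\la\e$. The coefficient $\a_n$ has mean zero and is independent of $p(x_n-0)$ and $q(x_n+0)$. Also $(1-\a_n)e^{q(x_n-0)}=(1+\a_n)e^{q(x_n+0)}$. Hence
\begin{equation}\label{mean}
\frac{m^\la(S_t)}t=\frac{3\sinh2\la\e}{\la\e^3}\cdot\frac{F(\e)}{\bar F}.
\end{equation}
The jump of $p$ at a lattice point gives $F(0)=F(\e)\,\E\cosh2u_n$, and $\E\cosh2u_n=\b/(\b-1)=1/(1-2\e)$. By \eqref{ric}, $F''=8\la^2\E(\sinh^2p\cosh p)$. Lemma 3 and an integration by parts show that, uniformly on $(0,\e)$,
$$ F\to K_1(\la)/K_0(\la),\qquad F''\to8\la K_2(\la)/K_0(\la). $$
The trapezoid rule now gives
$$ \frac{\bar F}{F(\e)}=\frac{1-\e}{1-2\e}-\frac{2\la K_2(\la)}{3K_1(\la)}\,\e^2+o(\e^2). $$
So \eqref{mean} equals $6\e^{-2}-6\e^{-1}-6+4\la^2+4\la K_2/K_1+o(1)$. It remains to use $K_2=K_0+2K_1/\la$. \hfill$\square$

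\smallskip
From now on $o(1)$ denotes a quantity which tends to zero in probability when first $\e\to0$ and then $\La\to\infty$, uniformly for $t$ in a bounded subset of $[0,\infty)$.

\smallskip\noindent
{\bf Lemma 9}. {\it Let $g=T_{-m}S_th_t$, where $m=m^1(S_t)+m^1(h_t)$. Then $J^\la(g)=o(1)$ for every fixed $\la\ge1$, and $\varrho(gH,H)=o(1)$.}

\smallskip\noindent
{\it Proof}. 1. Fix $a,b\ge1$. In $L^r$, the difference $V^b-V^a$ equals $4(b^2-a^2)+O(\e^{1/2})$ for $S_t$, and it equals $-4(b^2-a^2)+O(\La^{-1/2})+O(\e)$ for $h_t$. For the family $S_th_t$ the main terms cancel, and so $\E^a|I|=o(1)$. By Lemma 6 and \eqref{D},
$$ m^b-m^a=o(1),\qquad s^b-s^a=o(1). $$
These differences are not affected by the translation $T_{-m}$, and $m^1(g)=0$. So for fixed $\la$ and $N$ we have $s^\la(g)=\xi^N(g)+o(1)$.

By \eqref{cocycle}, $\xi^N(g)=\xi^N(h_t)+\xi^N(S_t)\circ\hat h_t$. The map $\hat h_t$ preserves $\PP^N$, which differs from $\PP$ by $O(N^{-1/2})$ in total variation. By Lemma 7, therefore, $\xi^N(g)$ is small in probability for large $N$, uniformly in $\La\ge2N$ and in small $\e$. Letting $N\to\infty$ we get $s^\la(g)=o(1)$, and hence $J^\la(g)=o(1)$.

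2. Suppose that the last assertion fails. Then there are $\La_j\to\infty$, $\e_j\to0$ and bounded $t_j$ along which $J^1(g)\to0$ in probability, while $\E\varrho(gH,H)$ stays away from zero. Pass to a subsequence along which the pair $(H,gH)$ converges in law. The limit $(H,H^*)$ is a pair of Brownian motions which differ with positive probability. By \eqref{flux} and Lemma 2 they have the same function $w=w^1$.

Put $P=e^p$ and $P^*=e^{p^*}$, with $\la=1$. Equations \eqref{ric} give
$$ (Pe^{2H})'=(1-P^2)e^{2H},\qquad(\log w+2H)'=w-2P, $$
and likewise for $H^*$. So $H^*-H$ is continuously differentiable, with derivative $P-P^*$. For $f=(P-P^*)e^{2H}$ we then find
$$ f'=\big[P^{*2}-P^2+2(P-P^*)P^*\big]e^{2H}=-f^2e^{-2H}. $$
The integral of $e^{-2H}$ diverges almost surely at both ends of the line. Hence the only global solution is $f=0$. Thus $H^*=H$, a contradiction. \hfill$\square$

\smallskip
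We can now prove statements (1)--(3). Let $t\ge0$, and put
$$ \Psi_{\La,t}^\e=T_{m-c_\e t}\,h_t^{-1},\qquad\text{so that}\qquad\Phi_t^\e=g\,\Psi_{\La,t}^\e . $$
Since $\Psi_{\La,t}^\e$ preserves $\PP$, Lemma 9 gives
\begin{equation}\label{close}
\varrho(\Phi_t^\e H,\Psi_{\La,t}^\e H)=o(1).
\end{equation}
For fixed $\La$ the number $m^1(h_t)$ converges as $\e\to0$, by \eqref{Vh} and Lemmas 2 and 3. By Lemma 8, $m-c_\e t$ converges too, and its limit is continuous in $t$.

Let $H^\e$ have the law $\PP_\e$, and let $H^\e\to H$ in probability. Such realizations exist by the theorems of Donsker and Skorokhod. By \eqref{conv},
$$ \Psi_{\La,t}^\e H^\e\to\Psi_{\La,t}H, $$
where $\Psi_{\La,t}$ is a finite composition of the maps \eqref{darb} and a translation. Together with \eqref{close} this shows that $\Psi_{\La,t}H$ is a Cauchy family in probability as $\La\to\infty$, uniformly for bounded $t$. Call its limit $\Phi_tH$. This is a measurable function of $H$ which does not depend on the realization, and $\Phi_t^\e H^\e\to\Phi_tH$ in probability. The reflection $n\mapsto-n$ reverses time in \eqref{schur} and preserves $\PP$, so negative $t$ are covered as well. This proves (2).

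The map $\Phi_t$ preserves the Wiener measure because $\Phi_t^\e$ preserves $\PP_\e$. Apply (2) to the new realizations $\Phi_s^\e H^\e\to\Phi_sH$ and $T_xH^\e\to T_xH$. We get the group law and the commutation with translations. By Lemma 2, $\Psi_{\La,t}H$ is continuous in $t$. The convergence being uniform in $t$, $\Phi_tH$ is continuous in probability. This proves (1). Finally, (3) follows from the same uniformity if $t$ is replaced by $\tau_\La\lfloor t/\tau_\La\rfloor$.

\section{The limit equation and the long time behavior of level lines}

It remains to prove statement (4). We keep the realization $H^\e\to H$. By Lemma 9,
$$ J^\la(\Phi_t^\e)=J^\la(\Psi_{\La,t}^\e)+o(1). $$
The flux on the right is the sum of the flux of a translation and of
$$ -\int_0^t(V_\tau^\la D^\la)(h_\tau h_t^{-1}H^\e)\,d\tau . $$
For fixed $\La$ the integrand is bounded in $L^2$. By \eqref{Vh}, \eqref{conv} and Lemma 2 it converges in probability to a function of $H$. As in Section 4, it follows that $J^\la(\Phi_t^\e)$ converges in probability to a function $J_t^\la(H)$. Both $J_t^\la(H)$ and $\Phi_tH$ can be chosen jointly measurable in $(t,H)$, since their approximants are. Put
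$$ y^\la(x,t)=J_t^\la(H)\,\E w^\la+\int_0^xw^\la(x';\Phi_tH)\,dx', $$
the expectation now being taken under the Wiener measure. This function is strictly increasing in $x$ and has range $\mathbb R$. Hence
\begin{equation}\label{sX}
s^\la(\Phi_t^\e)\to X^\la(t)\quad\text{in probability}.
\end{equation}

Apply the first identity in \eqref{I} to the Schur flow. Neither side changes when $S_\tau$ is replaced by $\Phi_\tau^\e$. By \eqref{VS}, $W_\tau=4(b^2-a^2)D^b+O(\e^{1/2})$ in $L^r$. By \eqref{sX}, statement (2) and Lemma 2, the integrand in $I$ converges in probability for each $\tau$ to
$$ 4(b^2-a^2)\,w^b(X^a(\tau);\Phi_\tau H)/\E w^b . $$
It is bounded in $L^2(\PP)$ by Lemma 6 and \eqref{D}. So we may pass to the limit under the integral, and \eqref{lagr} follows. Theorem 1 is proved. \hfill$\square$

\smallskip
The constant in Lemma 7 does not depend on time. This yields the velocities of the level lines, with an error of at most diffusive size.

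\smallskip\noindent
{\bf Theorem 10}. {\it There is an absolute constant $C$ such that, for all $\la\ge1$ and $t\ge0$,
$$ \E\,\Big|X^\la(t)+\Big(4\la^2+4\la\frac{K_0(\la)}{K_1(\la)}\Big)t\Big|^{1/2}\le C(1+t)^{1/4}\la^{-1/8}. $$
In particular, $X^\la(t)/t\to-\mu(\la)$ in probability as $t\to\infty$, and $X^\la(t)+\mu(\la)t\to0$ in probability as $\la\to\infty$.}

\smallskip\noindent
{\it Proof}. By \eqref{cocycle}, $\xi^\la(S_t)=\xi^\la(\Phi_t^\e)=s^\la(\Phi_t^\e)+m^\la(S_t)-c_\e t$. By \eqref{sX} and Lemma 8 this tends in probability to $X^\la(t)+\mu(\la)t$. Now apply Lemma 7 and Fatou's lemma. \hfill$\square$

\smallskip\noindent
{\sl Remark}. The last limit in Theorem 10 is the renormalization condition for the limit flow. Relation \eqref{lagr} is unchanged if the field and all the level lines are moved by a common function of time, while this condition is not.

\end{document}
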